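\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\dfn}[1]{{\bf #1}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ann}{\operatorname{ann}}
\newcommand{\End}{\operatorname{End}}

\title{Noether's bound for noncommutative invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1973, Bergman and Isaacs proved that if a group $G$ of order $n$ acts on a ring $R$ without $n$-torsion and $(R^G)^m=0$, then $R$ is nilpotent. They obtained the sharp bound $R^{nm}=0$ for solvable groups. We prove this bound for every finite group, and for every semisimple Hopf algebra of dimension $n$ over any field. In particular, every word of length $n$ lies in the two-sided ideal generated by the invariant free polynomials of positive degree. The proof uses Harder--Narasimhan filtrations. With the same method, and with no finiteness hypothesis on the algebras, we show that the Jacobson radical is stable under coactions of a semisimple Hopf algebra, and that a simple module splits into at most $n$ simple modules over the invariants. For an arbitrary Hopf algebra of dimension $n$, we show that an orbit of prime ideals has at most $n^2$ elements.
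\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let a finite group $G$ act linearly on the variables of the free algebra $k\langle x_1,\ldots,x_d\rangle$, where $k$ is a field in which $|G|\neq0$. The \dfn{Hilbert ideal} is the two-sided ideal generated by the homogeneous invariants of positive degree. For example, let $G$ exchange $x_1$ and $x_2$, and put $a=x_1+x_2$ and $b=x_1-x_2$. Both $a$ and $b^2$ are invariant, so the identity
$$4x_1x_2=a^2-ab+ba-b^2$$
places $x_1x_2$ in the Hilbert ideal.

For commuting variables, Noether's bound says that the invariants are generated in degrees at most $|G|$. In fact, every monomial of degree $|G|$ lies in the Hilbert ideal \cite{Noe,Fle,Fog}. For free variables the first statement fails. Wolf \cite{Wol} found that the symmetric free polynomials need infinitely many generators, and the same happens for every non-scalar action \cite{DF,Kha}. More recently, Cushing, Pascoe and Tully-Doyle \cite{CPT} constructed generators adapted to the Hilbert space geometry of free polynomials, and Derksen and Vol\v{c}i\v{c} \cite{DV} showed that finitely many generators suffice once division is allowed.

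Our subject is the second statement, about the Hilbert ideal. Its noncommutative form is governed by the following theorem \cite{BI}. Here and below, rings are associative, and a ring called $R$ need not have a unit.

\begin{theorem}[Bergman--Isaacs]
Let a group $G$ of order $n$ act by automorphisms on a ring $R$ with no additive $n$-torsion, and suppose $(R^G)^m=0$. Then $R$ is nilpotent of index at most
$$\prod_{i=1}^n\left(\binom ni+1\right)^m.$$
If $G$ is solvable, then $R^{nm}=0$.
\end{theorem}

Much of the theory of fixed rings rests on this result \cite{Mon80}. The solvable case reduces to the pigeonhole principle for abelian groups, and no such reduction exists for a nonabelian simple group. To our knowledge, it has remained open whether the bound $nm$ holds in general, and all known general bounds are at least exponential in $n$, even for $m=1$. Our main result removes the solvability hypothesis.

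\begin{theorem}\label{main}
Let a group $G$ of order $n$ act by automorphisms on a ring $R$ with no additive $n$-torsion. If $(R^G)^m=0$, then
$$R^{nm}=0.$$
\end{theorem}

Theorem \ref{main} is deduced from Theorem \ref{mainhopf} below, and both are proved in Section \ref{mainsection}.

\subsection{Some examples}
Apply Theorem \ref{main} to the free polynomials without constant term, modulo the ideal generated by products of $m$ invariants. This gives Noether's bound for free variables.

\begin{corollary}\label{words}
Let a group of order $n$ act linearly on $x_1,\ldots,x_d$, with $n\ne0$ in $k$. Every word of length $nm$ is a linear combination of products
$$w\,p_1\cdots p_m\,w',$$
where $w,w'$ are words, possibly empty, and the $p_i$ are homogeneous invariants of positive degree. In particular, the Hilbert ideal is generated by invariants of degree at most $n$.
\end{corollary}

Thus, for any complex representation of $A_5$, every word of length $60$ lies in the Hilbert ideal.

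The exponent $nm$ cannot be lowered for any $n$ and $m$. Let $\mathbb Z_n$ act on $R=x\mathbb C[x]/(x^{nm})$ by multiplying $x$ by a primitive $n$-th root of unity. Then $R^G$ is generated by $x^n$, so $(R^G)^m=0$, while $x^{j}\neq0$ for $1\le j<nm$.

\subsection{Hopf algebras}
The proof uses nothing special to groups. For an $H$-module algebra $R$, write $R^H$ for the set of $r$ with $h\cdot r=\eps(h)r$ for all $h\in H$.

\begin{theorem}\label{mainhopf}
Let $H$ be a semisimple Hopf algebra of dimension $n$ over any field, and let $R$ be an $H$-module algebra. For every $m\geq1$, the ideal generated by $(R^H)^m$ contains $R^{nm}$.
\end{theorem}

The need for such an analogue of the Bergman--Isaacs theorem is discussed in Skryabin's survey \cite{Skr19}. Bahturin and Linchenko \cite{BL} related it to polynomial identities and showed that no bound of this kind can exist unless $H$ is semisimple.

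Our method also describes how irreducible representations restrict to the invariants. We write $J$ for the Jacobson radical. Algebras called $A$ or $B$ have a unit.

\begin{theorem}\label{clifford}
Let $H$ be a semisimple Hopf algebra of dimension $n$ over any field.
\begin{enumerate}
\item For every $H$-comodule algebra $B$, the radical $J(B)$ is a subcomodule.
\item Let $A$ be an $H$-module algebra and $L$ a simple $A$-module. Then $(A\#H)\ot_AL$ is a direct sum of at most $n$ simple $A\#H$-modules, and $L$ is a direct sum of at most $n$ simple $A^H$-modules.
\item For every $H$-module algebra $A$, we have $J(A^H)=J(A)\cap A^H$.
\end{enumerate}
\end{theorem}

By duality, (1) says that every action of a finite-dimensional cosemisimple Hopf algebra preserves the Jacobson radical. This is the stability problem studied by Linchenko, Montgomery and Small \cite{LMS}. The earlier results on it assume that the algebra is finite-dimensional, is Artinian, or satisfies a polynomial identity or a similar finiteness condition; see \cite{LMS,Skr11,Skr19,Chi}. For group actions and gradings, the corresponding theory is classical \cite{CM,LP80,Mon80}.

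Finally, we can drop semisimplicity. The \dfn{core} of a subspace of a comodule is the largest subcomodule inside it. For a finite group action, two prime ideals have the same core exactly when they lie in the same orbit. The primes with a given core therefore play the role of an orbit in general.

\begin{theorem}\label{primes}
Let $H$ be any Hopf algebra of dimension $n$, let $B$ be an $H$-comodule algebra, and let $Q$ be the core of a prime ideal of $B$. At most $n^2$ prime ideals have core $Q$, and $Q$ contains a product of at most $n^2$ of them, repetitions allowed. If $H$ is semisimple, then $n^2$ can be replaced by $n$ in both places, and none of these primes contains another.
\end{theorem}

This extends to Hopf algebras a substantial part of the Lorenz--Passman theory of primes in crossed products \cite{LP79}. Montgomery and Schneider \cite{MS} formulated the Hopf versions of lying over and incomparability and proved them for several classes of Hopf algebras. For nonsemisimple $H$ we do not obtain their bound $n$ on the number of primes, nor incomparability. Theorems \ref{clifford} and \ref{primes} are proved in Section \ref{structure}.

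\subsection{Geometry}
For an abelian group and a word in eigenvectors, one lists the characters of the initial segments. Each letter adds a new character to the list until an invariant subword appears. We replace the length of this list by a slope in a Harder--Narasimhan filtration. The slopes lie between $1/n$ and $m$, and multiplication by any element of $R$ raises them by at least $1/n$.

Slope filtrations of a vector space with several distinguished subspaces are standard \cite{FW,And}. Their compatibility with actions of fusion categories is studied by Dell, Heng and Licata \cite{DHL}, and Lemma \ref{tensor} is a statement of that type. We prove everything that we use about these filtrations.

\subsection{Free analysis}
For a unitary representation, the case $m=1$ has a quantitative form on the row ball, the domain used in \cite{CPT}. The invariants of degree at most $n$ control all words of length $n$, with a constant independent of the number of variables.

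\begin{proposition}\label{rowball}
Let a group of order $n$ act unitarily on $x_1,\ldots,x_d$. Let $\mathcal U_\ell$ be an orthonormal basis for the homogeneous invariants of degree $\ell$, where the words are taken to be orthonormal. If Hilbert space operators $X_1,\ldots,X_d$ satisfy $\sum X_iX_i^*\leq1$, then
$$\Big\|\sum_{|w|=n}w(X)w(X)^*\Big\|\leq n^2\max_{1\leq \ell\leq n}\Big\|\sum_{u\in\mathcal U_\ell}u(X)u(X)^*\Big\|.$$
\end{proposition}

We prove Proposition \ref{rowball} in Section \ref{example}, which is independent of the rest of the paper.

\section{Example: A unitary action on free polynomials}\label{example}

Over $\mathbb C$, one can see directly why the degree $|G|$ suffices. Let $G$ have order $n$ and act by a unitary representation $\pi$ on the span $V$ of the variables. As in \cite{CPT}, identify the homogeneous polynomials of degree $n$ with the Hilbert space $V^{\ot n}$.

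For $0\leq j\leq n$, let $U_j(g)$ act by $\pi(g)$ on each of the first $j$ tensor factors and trivially on the rest. For $i<j$, the operator
$$P_{ij}=\frac1n\sum_{g\in G}U_i(g)^*U_j(g)$$
is the orthogonal projection onto
$$V^{\ot i}\ot\big(V^{\ot(j-i)}\big)^G\ot V^{\ot(n-j)}.$$
Its range lies in the Hilbert ideal. Put $W(g)=\sum_{j=0}^nU_j(g)$. Expanding, and then discarding the terms with $g\neq1$, we get
$$(n+1)+2\sum_{i<j}P_{ij}=\frac1n\sum_{g\in G}W(g)^*W(g)\geq\frac{(n+1)^2}{n}.$$
Equivalently,
\begin{equation}\label{average}
\binom{n+1}{2}^{-1}\sum_{i<j}P_{ij}\geq\frac1{n^2}.
\end{equation}
So the ranges of the $P_{ij}$ span $V^{\ot n}$, which is Corollary \ref{words} for $k=\mathbb C$ and $m=1$.

\begin{proof}[Proof of Proposition \ref{rowball}]
Let $\delta$ be the maximum in the statement, and let $M$ be the row $(w(X))_{|w|=n}$. The range of $P_{ij}$ has the orthonormal basis $wuw'$, where $|w|=i$, $u\in\mathcal U_{j-i}$ and $|w'|=n-j$. Hence
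$$M(P_{ij}\ot1)M^*=\sum_{w,u,w'}w(X)u(X)w'(X)w'(X)^*u(X)^*w(X)^*\leq\delta,$$
because $\sum_{|w|=\ell}w(X)w(X)^*\leq1$ for every $\ell$. Now \eqref{average} gives $MM^*\leq n^2\delta$.
\end{proof}

This argument depends on positivity. The next section develops a substitute that works over any field.

\section{Slope filtrations}

From now on, $H$ is a Hopf algebra of finite dimension $n$ over a field $k$, with counit $\eps$ and antipode $S$. It is semisimple only when we say so. Modules are left modules and comodules are right comodules. We write $\Delta(h)=h_1\ot h_2$ and $\rho(y)=y_0\ot y_1$, omitting summation signs. A tensor product of comodules has the coaction $x\ot y\mapsto x_0\ot y_0\ot x_1y_1$. A \dfn{Hopf module} is an $H$-module and comodule $Y$ for which the action $H\ot Y\to Y$ is a comodule map.

We use the following standard facts; see \cite{Mon93}.
\begin{itemize}
\item[(H1)] The antipode is bijective. Consequently, a finite-dimensional comodule has both a left and a right dual. Every comodule is the union of its finite-dimensional subcomodules.
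\item[(H2)] If $X$ is a finite-dimensional comodule, then $X\ot H\cong H^{\oplus\dim X}$ as comodules, by the map $x\ot h\mapsto x_0\ot x_1h$.
\item[(H3)] If $Y$ is a Hopf module and $Y^{\rm co}=\{y:\rho(y)=y\ot1\}$, then the action $H\ot Y^{\rm co}\to Y$ is bijective. This is the fundamental theorem of Hopf modules, applied to $H^{\rm op}$.
\item[(H4)] There are a nonzero $t\in H$ and an algebra map $\chi:H\to k$ with $th=\eps(h)t$ and $ht=\chi(h)t$ for all $h$. If $H$ is semisimple, then $\chi=\eps$, and we may take $t$ to be a central idempotent, which we call $e$.
\end{itemize}

\begin{definition}
A \dfn{marked comodule} is a comodule $Y$ with a finite list of linear subspaces $F_1,\ldots,F_r$, called its \dfn{marks}. They need not be subcomodules. A \dfn{morphism} is a comodule map that sends each mark into the corresponding mark. For a finite-dimensional subcomodule $U\subseteq Y$ and $s\in\mathbb R$, put
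$$\deg U=\sum_{j=1}^r\dim(U\cap F_j),\qquad \varphi_s(U)=\deg U-s\dim U.$$
\end{definition}

We give a subcomodule $U$ the marks $U\cap F_j$. If $X$ is a comodule, we give $X\ot Y$ the marks $X\ot F_j$. Direct sums are marked in the obvious way.

Suppose first that $Y$ is finite-dimensional. Since $(U+U')\cap F_j$ contains $(U\cap F_j)+(U'\cap F_j)$, we have
$$\varphi_s(U+U')+\varphi_s(U\cap U')\geq\varphi_s(U)+\varphi_s(U').$$
The function $\varphi_s$ takes finitely many values, and by this inequality a sum of maximizers is a maximizer. We define $Y(s)$ to be the largest subcomodule of $Y$ that maximizes $\varphi_s$.

\begin{lemma}\label{functor}
A morphism $f:Y\to Y'$ of finite-dimensional marked comodules sends $Y(s)$ into $Y'(s)$.
\end{lemma}
\begin{proof}
Put $U=Y(s)$, $U'=Y'(s)$, $N=U\cap f^{-1}(U')$ and $U''=f(U)+U'$. Then $f$ induces an isomorphism $U/N\to U''/U'$ and injections
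$$(U\cap F_j)/(N\cap F_j)\to(U''\cap F_j')/(U'\cap F_j').$$
Therefore
$$\varphi_s(U'')-\varphi_s(U')\geq\varphi_s(U)-\varphi_s(N)\geq0.$$
So $U''$ is a maximizer, and $U''\subseteq U'$.
\end{proof}

For an arbitrary marked comodule $Y$, let $Y(s)$ be the union of the $U(s)$ over all finite-dimensional subcomodules $U$. The union is directed by Lemma \ref{functor}, and that lemma remains true in any dimension. Applying it to inclusions and projections gives
$$(Y\oplus Y')(s)=Y(s)\oplus Y'(s).$$
We call the family $Y(s)$ the \dfn{slope filtration}. Since $\deg$ is monotone and $\deg U\leq r\dim U$,
\begin{equation}\label{range}
Y(0)=Y,\qquad Y(s)=0\quad\text{for }s>r.
\end{equation}

The next lemma is the reason that slope filtrations are useful for Hopf actions.

\begin{lemma}[Tensor lemma]\label{tensor}
For every marked comodule $Y$,
$$(H\ot Y)(s)=H\ot Y(s).$$
\end{lemma}
\begin{proof}
Each finite-dimensional subcomodule of $H\ot Y$ lies in $H\ot U$ for some finite-dimensional subcomodule $U$. So we may assume that $Y$ is finite-dimensional.

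Put $W=H\ot Y$, and let $X$ be a comodule of finite dimension $q$. The marks of $X\ot W$ are $X\ot H\ot F_j$, so (H2) gives an isomorphism $X\ot W\cong W^{\oplus q}$ of marked comodules. Hence $(X\ot W)(s)$ has dimension $q\dim W(s)$, and the maximum of $\varphi_s$ on $X\ot W$ is $q\varphi_s(W(s))$. The subcomodule $X\ot W(s)$ attains this maximum and has this dimension. Thus
\begin{equation}\label{absorb}
(X\ot W)(s)=X\ot W(s).
\end{equation}

By (H1), there is a comodule $X$ with a comodule map $X\ot H\to k$ that is a perfect pairing. It induces a morphism $X\ot W\to Y$. By \eqref{absorb} and Lemma \ref{functor}, we get $(\lambda\ot\id)W(s)\subseteq Y(s)$ for every $\lambda\in H^*$. That is, $W(s)\subseteq H\ot Y(s)$.

Using the other dual, there is a comodule $X'$ with a comodule map $k\to X'\ot H$ sending $1$ to $\sum\xi^{(i)}\ot h^{(i)}$, where the $\xi^{(i)}$ and the $h^{(i)}$ are bases. It induces a morphism $Y\to X'\ot W$. For $y\in Y(s)$ we get
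$$\sum\xi^{(i)}\ot h^{(i)}\ot y\in X'\ot W(s),$$
so each $h^{(i)}\ot y$ lies in $W(s)$. This is the reverse inclusion.
\end{proof}

When two lists of marks are in use, we indicate the list by a subscript.

\begin{corollary}\label{shift}
Let $Y$ be a Hopf module, and let $F$ and $F'$ be lists of $H$-submodules of $Y$. Suppose there is a constant $c$ such that
$$\deg_FZ=\deg_{F'}Z+c\dim Z$$
for every finite-dimensional Hopf submodule $Z$. Then $Y_{F'}(s)=Y_F(s+c)$ for all $s$.
\end{corollary}
\begin{proof}
A finite-dimensional subcomodule $U$ lies in the finite-dimensional Hopf submodule $HU$, so we may assume that $Y$ is finite-dimensional. For either list, the action $H\ot Y\to Y$ is a morphism. By Lemmas \ref{functor} and \ref{tensor}, $Y(s)$ is then a Hopf submodule. It is therefore the largest maximizer of $\varphi_s$ among Hopf submodules. On these, the function $\varphi_s$ for $F'$ equals the function $\varphi_{s+c}$ for $F$.
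\end{proof}

\section{The invariants generate all long products}\label{mainsection}

To prove the main theorem, we construct two lists of marks whose slopes differ by exactly $1/n$, such that $R$ carries the first list into the second.

Recall that the smash product $A\#H$ of an $H$-module algebra $A$ is the algebra on $A\ot H$ with subalgebras $A$ and $H$ and relations $ha=(h_1\cdot a)h_2$. It is a comodule algebra under $ah\mapsto ah_1\ot h_2$. Left multiplication by $H$ makes it a Hopf module with coinvariants $A$. Elements of $A^H$ commute with $H$. If $H$ is semisimple, then for $a\in A$ and $h\in H$,
\begin{equation}\label{smash}
hae=(h\cdot a)e,\qquad eae=e(e\cdot a).
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainhopf}]
The ideal generated by $(R^H)^m$ is $H$-stable. Since $R^H=e\cdot R$, the invariants of the quotient are the image of $R^H$. So we may assume $(R^H)^m=0$, and we must show that $R^{nm}=0$.

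Adjoin an invariant unit to get $A=k\oplus R$, and put $Y=A\#H$. Let $I_0=A$ and $I_{j+1}=R^HI_j$, so that
$$A=I_0\supseteq I_1\supseteq\cdots\supseteq I_m=0.$$
For $0\leq j<m$, define subspaces of $Y$ by
$$F_j=AeI_j,\qquad F_j'=ReI_j.$$
They are $H$-submodules by \eqref{smash}. From \eqref{smash} and $F_j=eI_j+F'_j$ we obtain
\begin{equation}\label{parts}
eF_j'=eI_{j+1},\qquad eF_j=eI_j,\qquad (1-e)F_j=(1-e)F'_j.
\end{equation}

Let $Z$ be a finite-dimensional Hopf submodule of $Y$. By (H3), $Z=HU$ for a subspace $U\subseteq A$ with $\dim Z=n\dim U$. Moreover $eZ=eU$, and the map $a\mapsto ea$ is injective on $A$. For any $H$-submodule $E$ of $Y$,
$$Z\cap E=(eZ\cap eE)\oplus\big((1-e)Z\cap(1-e)E\big).$$
So \eqref{parts} gives
$$\deg_FZ-\deg_{F'}Z=\sum_{j=0}^{m-1}\big(\dim(U\cap I_j)-\dim(U\cap I_{j+1})\big)=\frac{\dim Z}{n}.$$
By Corollary \ref{shift}, $Y_{F'}(s)=Y_F(s+1/n)$.

Left multiplication by an element of $R$ is a comodule map, and it sends $F_j$ into $F'_j$. By Lemma \ref{functor},
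$$R\,Y_F(s)\subseteq Y_{F'}(s)=Y_F(s+1/n).$$
By \eqref{range}, $Y=Y_{F'}(0)=Y_F(1/n)$. As $F$ consists of $m$ marks, we conclude that
$$R^{nm}\,Y\subseteq Y_F(m+1/n)=0.$$
Since $1\in Y$, this gives $R^{nm}=0$.
\end{proof}

We now pass from algebras over a field to rings.

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Lambda=\mathbb Z[1/n]$. Let $V$ be the free $\Lambda G$-module on $v_1,\ldots,v_{nm}$, let $T$ be its tensor algebra over $\Lambda$, and let $T_+$ be the part of positive degree. Let $I$ be the ideal generated by $(T_+^G)^m$. The component $M$ of degree $nm$ in $T/I$ is a finitely generated $\Lambda$-module.

Let $p$ be a prime not dividing $n$. By averaging, the invariants of $T_+/pT_+$ are the image of $T_+^G$. Theorem \ref{mainhopf}, applied with $H=\mathbb F_pG$, gives $M/pM=0$. This holds for every maximal ideal $(p)$ of $\Lambda$, so $M=0$. Thus $v_1\cdots v_{nm}\in I$.

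Given $r_1,\ldots,r_{nm}\in R$, there is an equivariant homomorphism $T_+\to R[1/n]$ with $v_i\mapsto r_i$. The invariants of $R[1/n]$ are $R^G[1/n]$, so this homomorphism kills $I$. Hence $r_1\cdots r_{nm}=0$ in $R[1/n]$. As $R$ has no $n$-torsion, the product vanishes in $R$.
\end{proof}

\section{Multiplication is almost strict}

A morphism is \dfn{strict} if it maps each mark onto the corresponding mark of its image. We now find finite-dimensional subcomodules on which all multiplication operators, suitably twisted, are nearly strict. This lets us count dimensions inside an arbitrary algebra.

Let $B$ be an $H$-comodule algebra. A \dfn{$(B,H)$-module} is a $B$-module and comodule $Y$ with $\rho(by)=b_0y_0\ot b_1y_1$. The algebra $B$ itself is an example. The core of a subspace $F\subseteq Y$ is $\rho^{-1}(F\ot H)$. In particular, the core of a $B$-submodule is a $B$-submodule, and the core of an ideal is an ideal.

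\begin{lemma}\label{gap}
If $F\subseteq Y$ has zero core, then every finite-dimensional subcomodule $U$ satisfies
$$\dim U/(U\cap F)\geq\frac{\dim U}{n}.$$
\end{lemma}
\begin{proof}
The map $U\to (U/(U\cap F))\ot H$ induced by $\rho$ is injective.
\end{proof}

Let $H$ act on the comodule $H\ot Y$ by left multiplication on the first factor. This makes $H\ot Y$ a Hopf module. For $b\in B$, define
$$T_b(h\ot y)=hS^{-1}(b_1)\ot b_0y.$$
The map $T_b$ is clearly $H$-linear. It is also a comodule map, since the coaction sends $T_b(h\ot y)$ to
$$h_1S^{-1}(b_3)\ot b_0y_0\ot h_2S^{-1}(b_2)b_1y_1=T_b(h_1\ot y_0)\ot h_2y_1.$$

For a tuple $x\in B^{\oplus l}$, we define $xy\in Y^{\oplus l}$ and $T_x:H\ot Y\to H\ot Y^{\oplus l}$ coordinatewise. If $F$ is a $B$-submodule, then $T_x$ sends $H\ot F$ into $H\ot F^{\oplus l}$. By (H4),
\begin{equation}\label{integral}
T_x(t\ot y)=t\ot xy.
\end{equation}

\begin{lemma}[Strictness lemma]\label{strict}
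Let $Y$ be a nonzero $(B,H)$-module, marked by finitely many $B$-submodules $F_j$, and let $\eta>0$. There is a nonzero finite-dimensional subcomodule $U\subseteq Y$ with the following property. For every $l$ and every $x\in B^{\oplus l}$, the $H$-modules
$$Z_j'=T_x\big(H\ot(U\cap F_j)\big)\ \subseteq\ Z_j=T_x(H\ot U)\cap\big(H\ot F_j^{\oplus l}\big)$$
satisfy $\sum_j\dim Z_j/Z'_j\leq\eta\dim U$.
\end{lemma}
\begin{proof}
By \eqref{range}, the set of $s$ with $Y(s)\neq0$ is nonempty and bounded above. So we can choose $s<s'$ with
$$Y(s)\neq0,\qquad Y(s')=0,\qquad s'-s\leq\eta/n.$$
Choose a finite-dimensional subcomodule $U_0$ with $U_0(s)\neq0$, and put $U=U_0(s)$. Then $U(s)=U$. By the tensor lemma, $W=H\ot U$ satisfies $W(s)=W$.

Given $x$, let $N$ and $Z$ be the kernel and image of $T_x$ on $W$. Since $\varphi_s(W)\geq\varphi_s(N)$,
$$\sum_j\dim Z_j'=\deg W-\deg N\geq s\dim Z.$$
The tensor lemma also gives $(H\ot Y^{\oplus l})(s')=0$. Hence $Z(s')=0$, and
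$$\sum_j\dim Z_j=\deg Z\leq s'\dim Z.$$
Subtract, and use $\dim Z\leq n\dim U$.
\end{proof}

The subcomodule $U$ does not depend on $x$. In each application, we choose $x$ after $U$. For an ideal $I$ of $B$, write $\ann_Y(I)=\{y\in Y:Iy=0\}$.

\begin{proposition}\label{fitting}
Suppose that $H$ is semisimple. For every nonzero $(B,H)$-module $Y$ and every ideal $I$ of $B$, the submodule $IY+\ann_Y(I)$ has nonzero core.
\end{proposition}
\begin{proof}
Apply the strictness lemma with the single mark $F_1=IY$ and with $\eta<1/n$. Since $U$ is finite-dimensional, there is a tuple $x$ of elements of $I$ whose kernel on $U$ is $U\cap\ann_Y(I)$.

We have $xU\subseteq F_1^{\oplus l}$. So \eqref{integral} gives $eZ_1=e\ot xU$ and $eZ'_1=e\ot x(U\cap F_1)$. Consequently,
$$\dim\frac{U}{(U\cap IY)+(U\cap\ann_Y(I))}=\dim\frac{xU}{x(U\cap F_1)}\leq\eta\dim U<\frac{\dim U}{n}.$$
The claim now follows from Lemma \ref{gap}.
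\end{proof}

\section{Structure of modules and prime ideals}\label{structure}

Put $K=H^*$. An $H$-comodule algebra $B$ is the same as a $K$-module algebra, and its subcomodules are its $K$-stable subspaces. A $(B,H)$-module is the same as a $B\#K$-module. The algebra $B\#K$ is free over $B$ on both sides, with any basis of $K$ as a basis \cite{Mon93}. We also write $S$ for the antipode of $K$.

\subsection{The Jacobson radical}

\begin{proof}[Proof of Theorem \ref{clifford}(1)]
Let $Y$ be a simple $B\#K$-module. By Proposition \ref{fitting} and simplicity,
$$Y=J(B)Y+\ann_Y(J(B)).$$
Since $Y$ is finitely generated over $B$, Nakayama's lemma gives $Y=\ann_Y(J(B))$. So $J(B)$ kills every simple $B\#K$-module, and therefore lies in the ideal $I=B\cap J(B\#K)$.

If $b\in I$, then $1-b$ is invertible in $B\#K$. Applying a left $B$-linear projection of $B\#K$ onto $B$, we see that $1-b$ has a right inverse in $B$. Hence $I\subseteq J(B)$, and the two are equal. Finally, $I$ is $K$-stable, because $\kappa\cdot b=\kappa_1bS(\kappa_2)$ in $B\#K$.
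\end{proof}

\subsection{Simple modules}
Part (1) has no hypothesis on the algebra, so it applies to the endomorphism ring of an injective module. Recall that a submodule is \dfn{essential} if it meets every nonzero submodule nontrivially. We use Utumi's theorem: the Jacobson radical of the endomorphism ring of an injective module consists of the endomorphisms with essential kernel \cite[Theorem 13.1]{Lam}.

\begin{theorem}\label{restriction}
Suppose that $H$ is semisimple. Every simple $(B,H)$-module $Y$ is a direct sum of at most $n$ simple $B$-modules.
\end{theorem}
\begin{proof}
Let $F$ be an essential $B$-submodule of $Y$. We first show that $F=Y$.

Choose an injective $B\#K$-module $M$ containing both $Y$ and $(B\#K)\ot_B(Y/F)$. Since $B\#K$ is a free right $B$-module with $1$ in a basis, $M$ is injective over $B$ and contains a copy of $Y/F$. Thus there is a $B$-linear map $Y\to M$ with kernel $F$. Let $C$ be a $B$-submodule of $M$ maximal subject to $C\cap Y=0$. Extend the map by zero on $C$, and then to an element $f$ of $\mathcal E=\End_B(M)$. The submodule $F\oplus C$ is essential in $Y\oplus C$, which is essential in $M$. So $f\in J(\mathcal E)$ by Utumi's theorem.

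For $g\in\mathcal E$ and $\kappa\in K$, define an operator on $M$ by $g\triangleleft\kappa=S(\kappa_1)g\kappa_2$. It lies in $\mathcal E$, since for $b\in B$,
$$S(\kappa_1)g\kappa_2b=S(\kappa_1)(\kappa_2\cdot b)g\kappa_3=bS(\kappa_1)g\kappa_2.$$
This makes $\mathcal E$ a right $K$-module algebra, or equivalently a comodule algebra over $H^{\rm cop}$. The Hopf algebra $H^{\rm cop}$ is semisimple, so Theorem \ref{clifford}(1) gives $f\triangleleft K\subseteq J(\mathcal E)$.

The space $f\triangleleft K$ is finite-dimensional and contains $f$. Its common kernel $N$ is therefore an essential $B$-submodule of $M$ contained in $\ker f$. The identity $g\kappa=\kappa_1(g\triangleleft\kappa_2)$ shows that $N$ is $K$-stable. So $N\cap Y$ is a nonzero $B\#K$-submodule contained in $F$, and $F=Y$.

A module with no proper essential submodule is semisimple. As $Y$ is finitely generated over $B$, we can write $Y=L_1\oplus\cdots\oplus L_q$ with each $L_i$ simple.

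It remains to bound $q$. For a $B$-module $L$, make $L\ot H$ a $(B,H)$-module with action $b(v\ot h)=b_0v\ot b_1h$ and coaction $\id\ot\Delta$. The composite
$$Y\xrightarrow{\ \rho\ }Y\ot H\to L_i\ot H$$
is a map of $(B,H)$-modules. It is nonzero, as we see by applying $\id\ot\eps$, so it is injective. Thus $Y\ot H$ has length at least $q^2$ over $B$. On the other hand, $y\ot h\mapsto y_0\ot y_1h$ identifies $Y^{\oplus n}$ with $Y\ot H$ as a $B$-module. Hence $q^2\leq nq$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clifford}(2) and (3)]
Let $B=A\#H$, and let $Y=B\ot_AL\cong H\ot L$, with the coaction inherited from $B$. By (H3), a $(B,H)$-submodule of $Y$ is generated by its coinvariants, and these form an $A$-submodule of $L$. So $Y$ is a simple $(B,H)$-module. By Theorem \ref{restriction}, it is a direct sum of at most $n$ simple $B$-modules $L_i$.

By \eqref{smash}, $eBe=eA^H\cong A^H$, and $eY=e\ot L$ is isomorphic to $L$ over this algebra. Each $eL_i$ is zero or simple over $eBe$. This proves (2).

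It follows that $J(A^H)$ kills every simple $A$-module, so $J(A^H)\subseteq J(A)\cap A^H$. Conversely, let $a\in J(A)\cap A^H$, and choose $c\in A$ with $(1-a)c=1$. Acting by $e$ gives $(1-a)(e\cdot c)=1$, with $e\cdot c\in A^H$. Hence the ideal $J(A)\cap A^H$ lies in $J(A^H)$.
\end{proof}

\subsection{Counting primes}
Now let $H$ be arbitrary. In proving Theorem \ref{primes} we may replace $B$ by $B/Q$, so we assume that some prime ideal $P$ has zero core.

Let $C$ be a nonzero $K$-stable ideal. The identities
$$(\kappa\cdot b)c=\kappa_1\cdot\big(b\,(S\kappa_2\cdot c)\big),\qquad c(\kappa\cdot b)=\kappa_2\cdot\big((S^{-1}\kappa_1\cdot c)\,b\big)$$
show that its left and right annihilators are $K$-stable. They lie in $P$, because $C$ does not. Therefore
\begin{equation}\label{dense}
bC=0\ \text{ or }\ Cb=0\quad\text{implies}\quad b=0.
\end{equation}

For a finite-dimensional $H$-module $M$, let $\mu(M)$ be the multiplicity of $\chi$ as a composition factor. We always have $\mu(H)\leq n$, and $\mu(H)=1$ when $H$ is semisimple.

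\begin{lemma}\label{chain}
Let $F_0\subseteq\cdots\subseteq F_q$ be ideals of $B$, and put
$$D_j=\{b:F_jb\subseteq F_{j-1}\},\qquad P_j=\{b:bF_j\subseteq F_{j-1}\}.$$
If every $D_j$ has zero core, then $q\leq n\mu(H)$ and every $P_j$ has zero core.
\end{lemma}
\begin{proof}
Apply the strictness lemma to $Y=B$, with marks $F_0,\ldots,F_q$ and with $\eta<1/(2n)$. Put $u=\dim U$ and $u_j=\dim(U\cap F_j)/(U\cap F_{j-1})$, so that $\sum u_j\leq u$.

Fix $j\ge1$. Choose a tuple $x\in F_j^{\oplus l}$ such that the map $U\to(F_j/F_{j-1})^{\oplus l}$ induced by $x$ has kernel $U\cap D_j$. By \eqref{integral}, $Z_j$ contains $t\ot xU$, on which $H$ acts through $\chi$. The image of this subspace in $Z_j/Z_{j-1}$ has dimension $\dim U/(U\cap D_j)$, which is at least $u/n$ by Lemma \ref{gap}. Also, $Z'_j/Z'_{j-1}$ is a quotient of $H^{\oplus u_j}$. Hence
\begin{equation}\label{weight}
\frac un\leq\mu(Z_j/Z_{j-1})\leq\mu(Z_j/Z'_j)+\mu(Z'_j/Z'_{j-1})\leq\eta u+\mu(H)u_j.
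\end{equation}
Summing over $j$ gives $q/n\leq q\eta+\mu(H)$. Since $\eta$ can be arbitrarily small, $q\leq n\mu(H)$.

Suppose that the core $C$ of $P_j$ is nonzero. The common kernel $N$ of the maps $T_c$ on $H\ot U$, for $c\in C$, is a Hopf submodule. We have $tN\subseteq t\ot U$, so \eqref{integral} and \eqref{dense} give $tN=0$. Since $N$ is a free $H$-module by (H3), $N=0$.

We can therefore choose a new tuple $x$, with entries in $C$, for which $T_x$ is injective on $H\ot U$. Since $C$ is a subcomodule and $CF_j\subseteq F_{j-1}$, this tuple satisfies $Z'_j\subseteq Z_{j-1}$. So
$$nu_j=\dim Z'_j/Z'_{j-1}\leq\dim Z_{j-1}/Z'_{j-1}\leq\eta u.$$
With \eqref{weight} this gives $u/n\leq2\eta u$, contrary to the choice of $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{primes}]
Let $\mathfrak p_1,\ldots,\mathfrak p_q$ be distinct primes with zero core, numbered so that $\mathfrak p_i\not\subseteq\mathfrak p_j$ for $i>j$. Put $F_j=\bigcap_{i>j}\mathfrak p_i$, with $F_q=B$. Then $F_{j-1}\subseteq\mathfrak p_j$ and $F_j\not\subseteq\mathfrak p_j$, so $D_j\subseteq\mathfrak p_j$. Lemma \ref{chain} gives $q\leq n\mu(H)$. This is the bound on the number of primes.

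Next consider a chain
$$0=F_0\subsetneq F_1\subsetneq\cdots\subsetneq F_q=B$$
in which $F_j=\ann_B(X_j)$ for some ideals $X_j$. The chain $0\subsetneq B$ is one example. We have $X_{j-1}F_j\neq0$ and $X_{j-1}F_jD_j=0$, so $D_j$ has zero core by \eqref{dense}. By Lemma \ref{chain}, $q\leq n\mu(H)$. Choose such a chain of greatest length. The corresponding ideals $P_j$ have zero core, and
$$P_1P_2\cdots P_q=0.$$

We claim that each $P_j$ is prime. Let $I$ and $I'$ be ideals with $II'\subseteq P_j$ and $I'\not\subseteq P_j$. The ideal
$$\ann_B(X_j+X_{j-1}I)=\{y\in F_j:Iy\subseteq F_{j-1}\}$$
contains $F_{j-1}+I'F_j$, which is strictly larger than $F_{j-1}$. Since the chain cannot be lengthened, this ideal equals $F_j$. Thus $I\subseteq P_j$, as claimed.

Finally, suppose that $H$ is semisimple and that $\mathfrak p'\subsetneq\mathfrak p$ are primes. Then $\ann_B(\mathfrak p)\subseteq\mathfrak p'$, so $\mathfrak p+\ann_B(\mathfrak p)=\mathfrak p$. By Proposition \ref{fitting}, $\mathfrak p$ has nonzero core. Hence no prime with zero core contains another.
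\end{proof}

\end{document}
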